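\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newcommand{\MMS}{\mathrm{MMS}}
\newcommand{\APS}{\mathrm{APS}}
\newcommand{\eps}{\varepsilon}

\title{A $\frac{9}{11}$ Approximation Guarantee for Maximin Share}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study what fraction of her maximin share (MMS) every agent can be promised when indivisible goods are divided among $n$ agents with additive valuations. For arbitrary $n$, the best known fraction is $\frac79$ \cite{HZ}, and no fraction above $\frac{20}{21}$ is possible \cite{EG1}.

We prove that $\frac9{11}$-MMS allocations exist for every $n$. The guarantee holds even for the AnyPrice share (APS), which is at least the MMS. For every $\eps>0$, a $(\frac9{11}-\eps)$-APS allocation can be computed in time polynomial in the input size and $1/\eps$.

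The algorithm fills only the innermost of the usual nested bags, and replaces its goods by less valuable ones before giving it away. The analysis identifies the five ways in which such a bundle can cost another agent too much, and pays for each of them with an explicit weight function.
\end{abstract}

\section{Introduction}

In discrete fair division, a set $M$ of indivisible goods is to be divided among $n$ agents. Each agent $i$ has a nonnegative additive valuation $v_i$. Since a proportional share cannot always be delivered, Budish \cite{Budish} proposed the \emph{maximin share}
\[
\MMS_i:=\max_{(P_1,\dots,P_n)}\ \min_j v_i(P_j),
\]
where the maximum is over the partitions of $M$ into $n$ bundles. This share cannot always be delivered either \cite{KPW}, and a central question of the area is how close one can get to it.

\paragraph{\boldmath $\alpha$-MMS}
An allocation is $\alpha$-MMS if every agent $i$ gets value at least $\alpha\cdot\MMS_i$. Existence was shown for $\alpha=2/3$ in \cite{KPW}, for $3/4$ in \cite{GHSSY}, and for $3/4+1/(12n)$ in \cite{GT}. The standard combination of reductions and bag filling cannot exceed $3/4+O(1/n)$ \cite{AGST1}. Akrami, Garg, Sharma, and Taki \cite{AGST2}, whose paper is our starting point, showed that it can still do better for agents of high priority, and hence in expectation. For all agents simultaneously, the factor was raised to $3/4+3/3836$ \cite{AG}, then to $10/13$ \cite{HKSS}, and then to $7/9$ \cite{HZ}.

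\paragraph{\boldmath $\alpha$-APS}
The \emph{AnyPrice share} \cite{BEF} is the value that an agent can buy with budget $1/n$ under the worst prices:
\[
\APS_i:=\min_{p\ge0,\ p(M)=1}\ \max\{v_i(S): S\subseteq M,\ p(S)\le 1/n\}.
\]
Some bundle of any $n$-partition is affordable, so $\APS_i\ge\MMS_i$. We define $\alpha$-APS allocations analogously. Our main result is the following.

\begin{theorem}\label{thm:exist}
For any number of agents with additive valuations, a $\frac9{11}$-APS allocation exists. In particular, a $\frac9{11}$-MMS allocation exists.
\end{theorem}

The step from $\frac79\approx0.778$ to $\frac9{11}\approx0.818$ is larger than all the earlier progress beyond $\frac34$ combined. It also passes the factor $\frac45$ known for four agents \cite{GHSSY}. We do not determine the optimal factor, which now lies between $\frac9{11}$ and $\frac{20}{21}$.

The proof is constructive, and its algorithm does not need to know the shares.

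\begin{theorem}\label{thm:alg}
For every $\eps>0$, a $(\frac9{11}-\eps)$-APS allocation can be computed in time polynomial in the input size and $1/\eps$.
\end{theorem}

Like \cite{GT,AGST1,AGST2}, we place the $2n$ best goods in the nested bags $\{j,2n+1-j\}$. Those algorithms then keep the bags fixed. We use the innermost bag only to decide how many goods the next bundle has, and we give away a least valuable acceptable bundle that it dominates. The bags are then formed anew. An agent for whom the goods outside the bags are small loses nothing by this change. For the other agents, it forces every expensive bundle to have a rigid form. Our analysis is \emph{oblivious} in the sense of \cite{AGST2}: an agent's guarantee does not depend on how the others behave.

\subsection{Further Related Work}

Better factors are known for special values of $n$. For three agents the optimal MMS factor is $39/40$ \cite{LZH}. As $n$ grows the factor tends to $1$ \cite{FG1}, although a loss of $\Omega(1/\log n)$ is unavoidable \cite{FG2}. The ordinal guarantee of $1$-out-of-$4\lceil n/3\rceil$ MMS from \cite{AGST2} has been improved asymptotically to $n+O(\sqrt{n\log n})$ bundles \cite{EG2} and to $n+O(\log^2n)$ bundles \cite{FG1}. These results do not improve the factor that holds for every $n$.

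Several of our ingredients come from earlier work. Heidari et al.\ \cite{HKSS} use reductions whose last good is pushed as far down as possible, and they modify valuations in the analysis. Huang and Lu \cite{HL} allocate lexicographically extreme bundles of chores. Huang and Zhou \cite{HZ} obtain an approximation scheme by lowering the thresholds of unserved agents, and we do the same. Our ladder functions are a form of the two-slope functions of Gomory and Johnson \cite{GJ}, and they play the role that dual feasible functions play in bin packing \cite{FS}.

\section{Preliminaries}

We write $t^+=\max(t,0)$. An instance is \emph{ordered} if $v_i(1)\ge v_i(2)\ge\cdots$ for every agent $i$. Sorting each agent's values gives an ordered instance with the same shares. Any allocation of it can be converted in polynomial time into an allocation of the original instance in which no agent is worse off \cite{BL,BK}. We therefore consider only ordered instances. Goods that our algorithm leaves over can be assigned arbitrarily.

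In the analysis, values are scaled so that the target is $27$ and the share is at least $33$.

\begin{definition}
A \emph{weight function} with \emph{capacity} $W>0$ is a nondecreasing function $f:[0,\infty)\to[0,\infty)$ with $f(0)=0$. The weight of a multiset of values, or of a set of goods, is the sum of $f$ over its values. We call $f$ \emph{valid} if every multiset of sum at least $33$ has weight at least $W$.
\end{definition}

\begin{definition}
Let $L\ge2$ be an integer and $\eta>0$. Let $\theta_0=0,\theta_1,\dots,\theta_{L-1}$ satisfy $\theta_1\ge\eta$, $\theta_j+\theta_{L-1-j}=33-\eta$ for all $j$, and
\begin{equation}\label{eq:ladder}
\theta_a+\theta_b+\theta_c\le33-\eta\quad\text{for all positive integers $a,b,c$ with }a+b+c=L-1.
\end{equation}
The corresponding \emph{ladder} is $F(t)=\min\{L,\ \min_j(j+(t-\theta_j)^+/\eta)\}$, with capacity $L$.
\end{definition}

\begin{lemma}\label{lem:ladder}
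A ladder rises linearly from $j$ to $j+1$ on $[\theta_j,\theta_j+\eta]$ and is constant between and after these intervals. It is valid, and it is \emph{symmetric}: $F(t)+F(33-t)=L$ for $t\in[0,33]$.
\end{lemma}
\begin{proof}
The conditions give $\theta_a+\theta_b\le\theta_{a+b}$ for $a+b\le L-1$. In particular $\theta_{j+1}\ge\theta_j+\eta$, which gives the shape. The map $t\mapsto33-t$ exchanges the rising intervals $j$ and $L-1-j$, which gives symmetry.

Let $\sum_e t_e\ge33$. We may assume that every $F(t_e)$ is attained at an index $j_e$, and that $J=\sum_ej_e<L$. Then $\sum_e\theta_{j_e}\le\theta_J\le33-(L-J)\eta$, so $\sum_eF(t_e)\ge J+(L-J)$.
\end{proof}

We use two families of ladders with $\theta_j=ju$. The ladder $G_u$ has $L=5$ and $\eta=33-4u$, for $7\le u\le7.5$. The ladder $H_u$ has $L=4$ and $\eta=33-3u$, for $8.25\le u\le9.375$.

\section{\texorpdfstring{$\frac9{11}$}{9/11}-MMS Algorithm}\label{sec:main}

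\subsection{Technical Overview}

Fix an agent, and call a good \emph{large} if she values it at more than $6=33-27$, and \emph{small} otherwise. Ordinary bag filling succeeds when bags are completed by small goods, because no bundle then costs her more than $33$. Our algorithm inherits this property (Lemma~\ref{lem:finish}). So only an initial run of \emph{hard} steps needs attention, and these allocate at most five goods each.

A hard step that costs more than $33$ reveals a gap in her values: the small goods that remain are much smaller than the large ones. The final bags can then be filled with little waste, so she can afford to value the small goods at more than their face value. We express this by a weight function under which the bundles given away are affordable. The right function depends on the form of the expensive steps (Lemma~\ref{lem:types}). When a function cannot pay for some early steps, we use another function up to the last such step and convert there.

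\subsection{Algorithm}

Each agent $i$ has a threshold $\tau_i>0$ and \emph{accepts} $S$ if $v_i(S)\ge\tau_i$. Let $k$ be the number of remaining agents. We always renumber the remaining goods $1,2,\dots$ in order, and call these numbers \emph{ranks}. We append dummy goods of value $0$ as needed, so that there are more than $2k$ goods and the last one is a dummy.

The goods $1,\dots,2k$ are the \emph{leaders}, and the others form the \emph{pool} $R$. The \emph{bags} are $B_j=\{j,2k+1-j\}$ for $1\le j\le k$. For $q\ge0$ let
\[
C_q=\{k,k+1\}\cup\{2k+1,\dots,2k+q\}.
\]
We list sets in increasing order of rank. A set $S$ is \emph{below} $S'$ if $|S|=|S'|$ and each rank in the list of $S$ is at least the corresponding rank in the list of $S'$. Given $q\ge1$, a \emph{candidate} is a set below $C_q$; for $q=1$ we also require it to contain two leaders. One candidate is \emph{later} than another if its list is lexicographically larger.

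\begin{algorithm}[htb]
\caption{Allocation for given thresholds}\label{algo}
\begin{algorithmic}[1]
\While{a remaining agent accepts some $\{j,r\}$ with $j\le k$ and $r\ge2k+1-j$}\Comment{Phase 1}
 \State Fix such a $j$, take the largest such $r$, and give $\{j,r\}$ to an agent who accepts it.
\EndWhile
\While{$k\ge1$}\Comment{Phase 2}
 \If{a remaining agent accepts some bag}
  \State Give it to her.\Comment{pair step}
 \Else\Comment{filling step}
  \State Find the least $q$ such that a remaining agent accepts $C_q$. If there is none, stop.
  \State Let $S$ be the latest candidate accepted by a remaining agent. Give $S$ to her.
 \EndIf
\EndWhile
\end{algorithmic}
\end{algorithm}

An agent leaves together with the goods she receives. Her latest acceptable candidate can be found greedily, one rank at a time, so Algorithm~\ref{algo} runs in polynomial time.

\begin{theorem}\label{thm:main}
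If $\tau_i\le\frac9{11}\APS_i$, then Algorithm~\ref{algo} gives agent $i$ a bundle that she accepts, whatever the other agents accept.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:exist} and~\ref{thm:alg}]
An agent with fewer than $n$ goods of positive value has share $0$, and we let her accept nothing. Every other agent has share at least her smallest positive value. Setting $\tau_i=\frac9{11}\APS_i$ for these agents gives Theorem~\ref{thm:exist}.

For Theorem~\ref{thm:alg}, start with $\tau_i=v_i(M)$. Whenever an agent with positive share is left unserved, multiply her threshold by $1-\eps$ and run the algorithm again. By Theorem~\ref{thm:main}, $\tau_i$ never falls below $(1-\eps)\frac9{11}\APS_i$. Hence the number of runs is polynomial.
\end{proof}

We now prove Theorem~\ref{thm:main}. Fix $i$, write $v=v_i$, and scale so that $\tau_i=27$ and $\APS_i\ge33$. Suppose that $i$ is never served. Then $k\ge2$ in every step that is carried out.

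\begin{observation}\label{obs:basic}
\begin{enumerate}
\item[(a)] If $S$ is below $S'$, the goods left by removing $S$ are, rank by rank, at least as valuable as those left by removing $S'$.
\item[(b)] The values $v(k)$ and $v(2k)$ never decrease. Every bag dominates, good by good, some bag of each earlier state. Every leader was a leader in all earlier states. In Phase~2 only filling steps with $q\ge2$ move goods into the pool, and these goods had rank $2k-1$ or $2k$.
\item[(c)] In a filling step, all bags, $C_{q-1}$, and all candidates later than $S$ have value less than $27$.
\end{enumerate}
\end{observation}
\begin{proof}
Parts (a) and (c) follow from the definitions. Every allocated set is below a bag or below $C_q$, so it has at most two leaders. Removing a bag or $C_q$ leaves the other bags intact. Together with (a), this gives (b).
\end{proof}

A filling step is \emph{hard} if $q$ exists and $v(2k+q)>6$. The \emph{hard run} is the part of Phase~2 before the first filling step that is not hard. It ends in the \emph{final state}. The next facts follow from Observation~\ref{obs:basic}(c) and the numbering of the leaders.

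\begin{observation}\label{obs:hard}
In a hard step $q\le3$, all leaders have values in $(6,21)$, and $v(k+1)<13.5$.
\begin{enumerate}
\item[(a)] If $q\ge2$, then $v(k)<15$, $v(2k+1)<9$, and $v(k+1)<(27-v(2k+1))/2<10.5$.
\item[(b)] If $q=3$, then $v(k)<9$, $v(k+1)<7.5$, and all ranks in $S$ are at least $2k-1$.
\item[(c)] Each new bag consists of a good $j<k$ and either its old partner or one of the two goods just before that partner. The new partner has old rank at least $k+1$, with one exception: if $k\notin S$, then $\{k-1,k\}$ is a new bag.
\end{enumerate}
\end{observation}

\subsection{Phase 1}

Let $\{j,r\}$ be allocated in Phase~1, with $a=v(j)$ and $t=v(r)$. Call it \emph{heavy} if $t>0$, $a>22$, and $a+t>33$. By the choice of $r$, a heavy pair has $a+v(r+1)<27$. Hence $v(r+1)<5$ and $t>6+v(r+1)$. So $t$ is the least large value and $v(r+1)$ is the greatest small value. From one heavy pair to the next, $t$ cannot decrease and $v(r+1)$ cannot increase.

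Using the last heavy pair, define $\delta_0=v(r+1)$, $\rho_0=6+\delta_0$, and $\mu_0=\min(t,11)>\rho_0$. If there is no heavy pair, let $\mu_0=\rho_0=6$. The following lemma is the only place where the share is used. Its proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:phase1}
Let $f$ be valid with capacity $W$. If there is a heavy pair, assume also that every multiset of sum at least $\rho_0$ has weight at least $f(\mu_0)$. Then the goods left after Phase~1 have weight at least $Wk$.
\end{lemma}

\subsection{The End of the Hard Run}

\begin{lemma}\label{lem:finish}
Suppose that in the final state all small goods have value at most $\delta$, and
\[
v(R)\ge\sum_{j=1}^k(27-v(B_j))+(k-1)\delta.
\]
Then agent $i$ is served.
\end{lemma}
\begin{proof}
Agent $i$ accepts $B_k\cup R$, so $q$ exists. The step is not hard, so good $2k+q$ and all later goods are small. Define
\[
\Psi=\sum_{g\in R}\min(v(g),\delta)-\sum_{j:\,v(B_j)<27}(27-v(B_j)+\delta).
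\]
Removing $C_q$ takes less than $27-v(B_k)+\delta$ from the pool, and so leaves $\Psi\ge-\delta$. Since $\Psi$ is nondecreasing in each value, the same holds after removing $S$.

Pair steps do not decrease $\Psi$. In a later filling step, $\Psi\ge-\delta$ implies $v(R)\ge27-v(B_k)$, so $q$ exists. Removing $C_q$ lowers the first sum by less than $27-v(B_k)+\delta$, so $\Psi\ge-\delta$ persists. Thus the algorithm cannot stop while $i$ remains.
\end{proof}

For a weight function $f$ with capacity $W$, define the \emph{surplus}
\[
\Phi_f=f(R)-\sum_{j}(W-f(B_j))^+=f(\text{all remaining goods})-Wk-\sum_j(f(B_j)-W)^+.
\]
It is nondecreasing in each value, and pair steps do not decrease it. A hard step is \emph{safe} for $f$ if it does not decrease $\Phi_f$. This is so whenever
\begin{equation}\label{eq:safe}
f(S)+\sum_{\text{new bags }B}(f(B)-W)^+\le W.
\end{equation}
By Observation~\ref{obs:basic}(a), we may bound the new surplus by pretending that some $S'$ is removed, provided $S$ is below $S'$.

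We say that $f$ has \emph{margin} $\gamma$ with \emph{unit} $\rho$ if $f(t)\le t/\rho$ for all remaining values $t$, and
\[
\rho\,(W-f(B))\ge27-v(B)+\gamma\quad\text{for every bag }B.
\]
In all our uses, $f$ has slope at most $1/\rho$ between remaining values. Then, by Observation~\ref{obs:basic}(b), a margin persists in all later states, and it suffices to check it on one pair of values that every bag dominates.

\begin{lemma}\label{lem:margin}
Suppose that, from some state of the hard run on, all small values are at most $\delta$ and $f$ has margin $\gamma$ with unit $\rho$. Suppose that $\gamma\ge\delta$ or $k=1$. Then:
\begin{enumerate}
\item[(a)] every later hard step whose last good is small is safe for $f$;
\item[(b)] if $\rho\,\Phi_f\ge-\gamma$ in the final state, then agent $i$ is served.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) $S$ is below the set formed by $C_{q-1}$ and the last good of $S$. Removing that set leaves the other bags intact, and its pool goods weigh at most $(27-v(B_k)+\delta)/\rho\le W-f(B_k)$.

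(b) We have $v(R)\ge\rho f(R)\ge-\gamma+\sum_j(27-v(B_j)+\gamma)$. Apply Lemma~\ref{lem:finish}.
\end{proof}

\subsection{Wasteful Steps}

In a hard step, let $e_1\ge\dots\ge e_{q+2}$ be the values in $S$, and write $x=e_1$, $y=e_2$, and $z=e_{q+2}$. The step is \emph{wasteful} if $v(S)>33$.

\begin{lemma}\label{lem:types}
In a wasteful step, let $\delta$ be the value of the good that follows the last good of $S$. Then
\[
\delta<27-(v(S)-z)<\min(5,z-6).
\]
So $z$ is the least large value and $\delta$ is the greatest small value. The step has one of five types.
\begin{description}
\item[Gap.] There is an $s$ with $v(2k)\le s<7.5$, $x>\max(s+6,12.75)$, and $x+s+z<27$. Before the step no value lies in $(s,12]$, and after it no value lies in $(s,x)$.
\item[Five.] $q=3$.
\item[Four.] $q=2$ and the goods of $S$ have consecutive ranks.
\item[Outer.] $q=1$, the leaders in $S$ are $k$ and $2k$, $x>15$, and $2y+z<27$.
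\item[Boundary.] $q=1$ and the leaders in $S$ are $2k-1$ and $2k$.
\end{description}
\end{lemma}
\begin{proof}
If replacing $g\in S$ by $g+1\notin S$ gives a candidate, this candidate is later, so
\begin{equation}\label{eq:gap}
v(g+1)<27-(v(S)-v(g))<v(g)-6.
\end{equation}
Applying this to the last good, and using $v(S)-z>22$, gives the first claim.

Let $q=1$, and let $r<r'$ be the leaders in $S$. Suppose $r'<2k$, and put $s=v(r'+1)\ge z$. By \eqref{eq:gap}, $x+s+z<27$ and $y>s+6>12$. Also $r'=r+1$, since otherwise replacing $r$ by $r+1$ gives value at least $2y+z>27$. From $2x+z>33$ and $x+2z<27$ we get $x>13$. From $2s+6+z<27$ we get $s<7.5$. This is a gap step. If $r'=2k$ and $r<2k-1$, then \eqref{eq:gap} for $r$ gives $2y+z<27$. Hence $y+z<18$ and $x>15>v(k+1)$, so $r=k$. This is an outer step. The remaining case is a boundary step.

Let $q=2$. Since $6<e_4\le e_2<10.5$, the last three goods are consecutive by \eqref{eq:gap}. Suppose the first good $r$ is not adjacent to them, and put $s=v(r+1)\ge e_2$. Then $s+e_2+e_3+e_4<27$ and $x>s+6$. So $e_2+e_3+e_4<20.25$ and $x>12.75$, whence $r=k$. Finally $x+s+z\le v(C_1)<27$, and $s<7.5$ as before. This is a gap step.
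\end{proof}

We note three consequences. After a gap step, $v(k)>12$. After a step of type four, all large values are at least $x>8.25$. After an outer or boundary step, $v(k)+v(k+1)>22$, so all later hard steps have $q=1$. In particular, any wasteful step that precedes a hard step with $q=3$ has type five.

When there is a wasteful step, call $\rho>0$ \emph{legal} if $\rho\le\max(6,5+\delta)$, where $\delta$ belongs to the last wasteful step. If there is a heavy pair, then $\rho\le\rho_0$ for every legal $\rho$, and $\mu_0$ is at most every large value in Phase~2. So Lemma~\ref{lem:phase1} gives the following.

\begin{observation}\label{obs:start}
Let $f$ be valid, with $f(t)\ge\min(1,t/\rho)$ for a legal $\rho$, and with $f(\ell)\le1$ for some large value $\ell$ present in Phase~2. If every bag at the start of Phase~2 weighs at most $W$, then $\Phi_f\ge0$ at that time. For a symmetric $f$ the condition on bags always holds.
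\end{observation}

\subsection{Linear Weights}\label{sec:linear}

\begin{lemma}\label{lem:waste}
In every hard step, $v(S)+\sum_{\text{new bags }B}(v(B)-33)^+\le\max(33,v(S))$.
\end{lemma}
\begin{proof}
Let $q=1$. If the leaders in $S$ form a bag, the sum is $0$. Otherwise, pair their two partners and keep the other old bags. Pairing largest with smallest minimizes the sum of any convex function of the pair values, by the usual exchange argument. So the sum is at most $(54-x-y-33)^+$. If this is positive, then $z\le y<10.5$, and the left side is at most $21+z<33$.

Let $q\ge2$. By Observation~\ref{obs:hard}, only the bag $\{k-1,k\}$ can exceed $31.5$, and it arises only if $k\notin S$. In that case, add the inequalities $v(B_{k-1})<27$ and $v(C_{q-1})<27$. This gives $v(S)+v(k-1)+v(k)<54+v(2k+q)<66$.
\end{proof}

For $6\le\rho\le\mu$, let $w_{\mu,\rho}(t)=\max\{t,\ \mu\min(1,t/\rho)\}$, with capacity $33$.

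\begin{lemma}\label{lem:linear}
Consider a state of the hard run before which all wasteful steps have type five. If there are none, let $w=w_{\mu_0,\rho_0}$. Otherwise let $w=w_{\mu,6}$, where $\mu$ is the least value allocated in the last of them. Let $\iota$ be the slope of $w$ at $0$. Then $w(t)=t$ for the remaining large values and $w(t)=\iota t$ for the remaining small values, and:
\begin{enumerate}
\item[(a)] In the first case $\Phi_w\ge0$. In the second case $\Phi_w\ge-0.6$ and $\iota<9/8$.
\item[(b)] With unit $1/\iota$, $w$ has a margin of at least the greatest small value, and of at least $3$ in the second case.
\item[(c)] $\iota\rho\le\max(\rho,\ell)$ for every legal $\rho$ and every remaining large value $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the second case $4\mu<27$, so $\mu<6.75$ and all small values are below $0.75$. The description of $w$ and part (c) follow, because a legal $\rho$ is at most $6$ in the second case and at most $\rho_0$ if there is a heavy pair.

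If every bag contains large goods of total value at least $\Lambda$, then $w$ has margin
\begin{equation}\label{eq:margin}
(33-\Lambda)/\iota-(27-\Lambda).
\end{equation}
For $\iota=1$ this is $6$. At the last heavy pair, every bag contains a value above $22$ or two values that are at least $\mu_0$, and this persists. So in the first case we may take $\Lambda=2\mu_0$. The margin is then at least $\delta_0+198/\mu_0+2\mu_0-39>\delta_0$. In the second case $\Lambda=2\mu$ gives $198/\mu+2\mu-39>3$. This proves (b).

By Lemmas~\ref{lem:margin}(a) and~\ref{lem:waste}, hard steps that are not wasteful are safe for $w$. With Lemma~\ref{lem:phase1}, this proves (a) in the first case. In the second case, it remains to prove (a) just after the last wasteful step.

Let $\beta=v(k)$ at that step. Since $2(e_2+e_5)<27$, we have $e_1+e_3+e_4>19.5$. Since $e_1\le v(k+1)$ and $v(C_2)<27$, we get $\beta<27-e_1-e_3-e_4$. Thus $\beta<7.5$ and $\beta<27-3\mu$. Let $K=\max(33,5\mu)$, and let $f(t)=w(t)+(K-33)\mathbf 1[t>\beta]$, with capacity $K$.

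To see that $f$ is valid, we need only consider $\mu>6.6$ and a multiset with no value above $\beta$ and at most four values that are at least $6$. Its other values sum to at least $33-4\beta>12\mu-75$. So its weight is at least
\[
33+(\mu/6-1)(12\mu-75)=5\mu+2(6.75-\mu)(8-\mu)\ge K.
\]
In Phase~2, up to the state just after the step, every bag weighs at most $21+7.5+(K-33)<K$. Hence $\Phi_f\ge0$ at the start, by Lemma~\ref{lem:phase1}.

Earlier hard steps allocate only values that are at most $\beta$, and they are safe. Indeed, a set of at most four such goods weighs less than $30$, and five goods of value at most $\mu$ weigh at most $5\mu$. If the first of five goods exceeds $\mu$, then replacing it by the surviving good of value $\mu$ gives a later candidate. So the set weighs less than $7.5+\frac\mu6(27-\mu)<33$.

The step itself has weight $v(S)<27+\mu\le K+0.6$. After it, at most $k$ values exceed $\beta$, so the remaining goods have $w$-weight at least $Kk-0.6-(K-33)k$. No bag exceeds $33$, so $\Phi_w\ge-0.6$.
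\end{proof}

If a hard step starts in a state as in Lemma~\ref{lem:linear}, then part (a) and $v(C_{q-1})<27$ give
\begin{equation}\label{eq:convert}
w(R\setminus C_q)\ge\sum_{j<k}(33-v(B_j))-(v(2k+q)-5.4).
\end{equation}

\begin{lemma}\label{lem:case0}
Suppose there is no gap step. Then agent $i$ is served if there is no wasteful step, if the last one has type five, or if the last one has type four and $z\le8.25$.
\end{lemma}
\begin{proof}
The first two cases follow from Lemmas~\ref{lem:linear} and~\ref{lem:margin}(b). In the third, all earlier wasteful steps have type five. Take $w$ from Lemma~\ref{lem:linear} just before the step. By Lemma~\ref{lem:waste}, the step lowers $\Phi_w$ by at most $v(S)-33<2.25$, and all later hard steps are safe.

After the step all leaders have value at least $x\in(8.25,10.5)$. By \eqref{eq:margin} there is a margin $\gamma$ with $\iota\gamma=6-(\iota-1)(27-2x)$. If there was a step of type five, then $\iota\gamma>4>0.6+2.25$. Otherwise, use $\iota\le z/6\le11/8$ and $3x\ge v(S)-8.25$ to get
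\[
\iota\gamma\ge0.75x-4.125\ge(v(S)-8.25)/4-4.125\ge v(S)-33.
\]
Either way, Lemma~\ref{lem:margin}(b) applies.
\end{proof}

\subsection{A Gap Step Occurs}

\begin{lemma}\label{lem:G}
Let $7\le u\le7.5$. A hard step with $v(2k+1)\le u$ and $\min(v(k),15)\le2u$ is safe for $G_u$ if
\begin{enumerate}
\item[(i)] $v(2k)\le u$, and also $v(2k-1)\le u$ in case $q=3$; or
\item[(ii)] $q=1$ and $e_1<15$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show $G_u(S)\le5$. Let $q=1$. If $e_1<15$, the weight is at most $2+2+1$. Otherwise (i) holds, and the first good together with $2k$ and $2k+1$ is accepted. So $2k\in S$, and the weight is at most $3+1+1$.

Let $q=2$, so that $e_1<15$. If $e_2\le u$, the weight is at most $2+3$. Otherwise the first good together with $2k,2k+1,2k+2$ is a later candidate. Then $e_2\le e_1<9$, and $G_u(9)\le1.5$. For $q=3$, all five values are at most $u$.

A new bag weighs at most $3+2$, unless it is $\{k-1,k\}$ and $v(k)>2u$. In that case $v(k)>15$, $u=7.5$, $q=1$, and $k\notin S$. For $a\ge15$ and $a+b<27$ we have $G_{7.5}(a)+G_{7.5}(b)\le4.5$ whenever $a<21$. Apply this to $(v(k),e_1)$ and to $(v(k-1),e_2)$. Then $S$ and this bag together weigh at most $10$, so \eqref{eq:safe} holds.
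\end{proof}

\begin{lemma}\label{lem:casegap}
If there is a gap step, then agent $i$ is served.
\end{lemma}
\begin{proof}
Take $x,s,z,\delta$ from a gap step, and note that $x<15$. In the final state let $m=v(2k)$ and $\alpha=\min(v(k),15)$. Then $\alpha\ge x$ and $m\ge z>6+\delta$. Either $m\le s$ or $m\ge x$.

\emph{Case 1: $m\le s$.} Let $u=\max(7,m,\alpha/2)$. Every hard step satisfies Lemma~\ref{lem:G}(i); for $q=3$, note that all later leaders have value at least the current $v(2k-1)$. So $\Phi_{G_u}\ge0$ in the final state. All final bags dominate $(\alpha,m)$, so with unit $33-4u$ there is a margin of $66-8u-(27-\alpha-m)$. By Lemma~\ref{lem:margin}(b), it suffices to show that $E:=27-\alpha-m+\delta\le66-8u$.

We have $E<21-\alpha$, which settles the cases $u=7$ and $u=\alpha/2$. If $u=m$, use $x>m+6$ and $z<27-x-m<21-2m$. They give $E<21-x-m+z<36-4m\le66-8m$.

\emph{Case 2: $m\ge x$.} Consider the last hard step with $v(2k)\le s$. It is the gap step or a later one. By Lemma~\ref{lem:G}(i), $\Phi_{G_{7.5}}\ge0$ at its start. Each bag has a value at most $7.5$ or two values in $(12,15)$, so it weighs at most $4$. Since $v(k)>12$, we have $q\le2$. If $q=2$, then $v(k)<15$ and $v(k+1)\le s$, so $B_k$ weighs at most $3$. Hence
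\[
U:=\sum_{g\in R}\min(1,v(g)/3)=G_{7.5}(R)\ge k-1+q.
\]
So $U\ge k$ after the step. All later hard steps have $q=1$, so $U\ge k$ in the final state, and $v(R)\ge3k$ there. Every final bag has value above $25.5$, and $\delta<1.5$. Lemma~\ref{lem:finish} applies.
\end{proof}

From now on we assume that there is no gap step.

\subsection{The Last Wasteful Step Has Type Four}

Weight functions of capacity $4$ cannot pay for bundles of five goods. The next lemma lets us start using them after the last such bundle.

\begin{lemma}\label{lem:convert}
Let $\rho\le6.375$ be legal, and let $a_0=25.5-\max(\rho,6)$. Let $f$ have capacity $4$ and satisfy
\[
f(t)\ge\min(1,t/\rho)\ \text{ for all }t,\qquad f(t)\ge\min\{2,\,1+(t-10.5)^+/6\}\ \text{ for }t>6,
\]
and $f(a_0)\ge3$. Then $\Phi_f\ge-1/4$ after every hard step with $q=3$.
\end{lemma}
\begin{proof}
Let $c=v(2k+3)<6.75$ and $\kappa=\max(c,\rho)$. Lemma~\ref{lem:linear} applies before the step. By its part (c), used for $\rho$ and for $6$, we have $w\le\kappa f$ on $R\setminus C_3$.

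Consider a bag $B$ with values $a\ge b$. Since $v(C_2)<27$, we have $b<13.5-c$, so $33-v(B)>19.5+c-a$. We claim that $\kappa(4-f(B))^+\le33-v(B)$. For $a\ge a_0$ the left side is $0$. For $16.5\le a<a_0$ it is at most $\kappa\le19.5+c-a_0$. For $a<16.5$ it is at most
\[
6.75+1.125\min(6,16.5-a)\le24-a.
\]
By \eqref{eq:convert}, removing $C_3$ leaves a surplus of at least $-(c-5.4)/\kappa>-1/4$.
\end{proof}

For $8.25<\mu\le9.375$ and a legal $\rho\le\min(33-3\mu,6.375)$, define, with capacity $4$,
\[
h_{\mu,\rho}(t)=\begin{cases}\min(1,t/\rho)&\text{if }t\le6,\\ \max(1,H_\mu(t))&\text{if }6<t<18.75,\\ \max(3,H_\mu(t))&\text{if }t\ge18.75.\end{cases}
\]
It is valid because it is at least $H_\mu$, and it satisfies the hypotheses of Lemma~\ref{lem:convert}.

\begin{lemma}\label{lem:H}
Suppose that at the start of a hard step with $q=2$ all large values exceed $8.25$, and four large goods have value at most $\mu$. Then $\Phi_h\ge-1/4$ at that time, where $h=h_{\mu,\rho}$.
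\end{lemma}
\begin{proof}
At that time, and hence at all earlier times, $v(k)<10.5$. By Observation~\ref{obs:start} and Lemma~\ref{lem:convert}, it suffices to show that earlier hard steps with $q\le2$ are safe and that the initial bags weigh at most $4$.

If $q=1$, then $h(S)\le3h(10.5)\le4$. Let $q=2$, and let $g_1<g_2<g_3<g_4$ be the current ranks of the four goods. If $g_1<k$, then $e_1\le\mu$. Otherwise, $\{g_1,g_2,g_3,g_4\}$ is an accepted candidate if $g_3>2k$, and $\{g_1,g_2,2k+1,2k+2\}$ is one if $g_3\le2k$. Again $e_1\le\mu$, so $h(S)\le4$.

Consider an initial or new bag with values $a\ge b$. If $b\le\mu$, it weighs at most $3+1$. If $b>\mu$ and $a<18.75$, it weighs at most $4$ by symmetry. The case $b>\mu$ and $a\ge18.75$ cannot occur. Indeed, the old partner has value below $8.25$, so the four goods precede it, and $b\le\mu$ by Observation~\ref{obs:hard}(c).
\end{proof}

\begin{lemma}\label{lem:casefour}
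If the last wasteful step has type four and $z>8.25$, then agent $i$ is served.
\end{lemma}
\begin{proof}
Let $\mu=x\le v(k+1)<9.375$, so that $\delta<10.5-\mu$. Let
\[
\rho=\min\{33-3\mu,\ \max(6,5.25+\delta/2)\},
\]
which is legal, and let $h=h_{\mu,\rho}$. By Lemma~\ref{lem:H}, $\Phi_h\ge-1/4$ before the step. The step is safe, since $h(S)=4$ and each new bag has one value below $18.75$ and one below $10.5$.

Afterwards all large values lie in $[\mu,18.75)$, and $h$ has margin $\gamma=2\rho-27+2\mu$ with unit $\rho$. If $\rho=33-3\mu$, then $\gamma=39-4\mu$; otherwise $\gamma\ge2\rho-10.5$. In both cases $\gamma\ge\max(\delta,\rho/4)$.

Later hard steps whose last good is small are safe by Lemma~\ref{lem:margin}(a). Any other later hard step has $v(S)\le33$, so $q=1$ and $h(S)\le4-(33-v(S))/(33-3\mu)$. By symmetry, a new bag $B$ weighs at most $4+(v(B)-33)^+/(33-3\mu)$. So the step is safe by Lemma~\ref{lem:waste}, and Lemma~\ref{lem:margin}(b) applies.
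\end{proof}

\subsection{The Last Wasteful Step Is an Outer Step}

\begin{lemma}\label{lem:caseouter}
If the last wasteful step is an outer step, then agent $i$ is served.
\end{lemma}
\begin{proof}
Take $x,y,z,\delta$ from that step, and let $D=27-x-y$. Then $\delta<D<z-6\le y-6$, and $D<21-2y$. So $D<3$. All pool values are at most $y$ throughout the hard run. A later hard step whose last good is large does not allocate good $k$, as it would then be wasteful. So it has $e_1\le v(k+1)<27-x$.

\emph{Case 1: $y\le7.5$.} We use $G_{7.5}$. The hard steps up to and including the outer step are safe by Lemma~\ref{lem:G}(i). Afterwards all bags dominate $(x,y)$, so with unit $3$ there is a margin of $3-D\ge D>\delta$. Later hard steps are safe by Lemmas~\ref{lem:margin}(a) and~\ref{lem:G}(ii), and Lemma~\ref{lem:margin}(b) applies.

\emph{Case 2: $y>7.5$.} Let $g$ and $g'$ be the goods of ranks $2k-1$ and $2k$ at the outer step, and let $m=v(g)\ge y$. Then $m+y+z<27$ and $m<27-x<y+z-6<21-m$. Put $\eta=\min(D,21-2m)$, so that $0<27-x-m\le\eta$. Let $F$ be the ladder with $L=8$, this $\eta$, and
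\[
(\theta_1,\dots,\theta_7)=(\eta,\ m,\ 21-m,\ 12+m-\eta,\ 33-m-\eta,\ 33-2\eta,\ 33-\eta).
\]
Condition \eqref{eq:ladder} reads $2\eta\le m$, $\eta\le21-2m$, $2\eta\le2m-9$, and $\eta\le12-m$. All four follow from $\eta\le\min(m-6,21-2m)$.

Let $f(t)=F(t)/2$ for $t<19.5$, and $f(t)=\max(3,F(t)/2)$ otherwise, with capacity $4$. Then $f(m)=1$ and $f(21-m)=1.5$. Also $f(x)\le2$, since $x\le\theta_4$. A bag weighs at most $4$ if its smaller value is at most $m$. By symmetry, it also does if its values are at most $13.5$ and below $19.5$, respectively. In particular this covers every bag of value below $27$. Observation~\ref{obs:start} and Lemma~\ref{lem:convert} apply with $\rho=2\eta$. We show that all hard steps with $q\le2$ are safe. Below, $r$ denotes the current rank of $g$.

\emph{Steps with $q=2$.} They precede the outer step. If $r\ge k$, then $\{g,g',2k+1,2k+2\}$ is an accepted candidate, and if $r<k$, then $v(k)\le m$. So $e_1\le m$ and $f(S)\le4$. Also $v(k)<13.5$, because $v(k)\le m$ or $v(k)+m+6<27$. If a new bag has a value of at least $19.5$, the old partner had value below $7.5$. Then $g$ and $g'$ precede that partner, so the new partner has value at most $m$. Thus all new bags weigh at most $4$.

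\emph{Steps with $q=1$, $e_1\le21-m$, and $e_2\ge m$.} Here $f(S)\le4$. A good $j<k$ that changes partner had a partner of value at least $m$, so $v(j)<19.5$. Hence only $\{k-1,k\}$ can weigh more than $4$. For $6<t\le21-m$ we have $F(t+6)\ge F(t)+1$. This holds for $t\le m$ because $m+\eta\le12$, and for $t>m$ because $t+6-\theta_3\ge t-\theta_2$. If $k\notin S$, the pairs $(v(k),e_1)$ and $(v(k-1),e_2)$ have sums below $27$, so by symmetry each weighs at most $3.5$. Then $S$ and $\{k-1,k\}$ together weigh at most $8$, and \eqref{eq:safe} holds.

\emph{Steps with $q=1$ up to and including the outer step.} If the second good of $S$ precedes $g$, then the first good together with $g$ and $2k+1$ is a later candidate. So $e_1<21-m$, and the previous paragraph applies. Otherwise $S$ is below $\{k,\max(r,k+1),2k+1\}$, which weighs at most $2+1+1$. After removing that set, each changed bag has one value below $19.5$ and one below $13.5$.

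\emph{Steps after the outer step.} Now all bags dominate $(x,m)$, and all values are below $19.5$. With unit $2\eta$ there is a margin $\gamma=2\eta-(27-x-m)\ge\eta$. If $k\ge3$ at the outer step, then $\{2k-2,2k-1,2k+1\}$ was a later candidate. So $2m+z<27$ and $\eta=D>\delta$. Otherwise only agent $i$ remains. Hence Lemma~\ref{lem:margin} applies, and hard steps whose last good is small are safe. The others have $e_2\ge m$ and $e_1<27-x\le m+\eta\le21-m$, so they were treated above.

Thus $\Phi_f\ge-1/4\ge-\gamma/(2\eta)$ in the final state, and Lemma~\ref{lem:margin}(b) applies.
\end{proof}

\subsection{The Last Wasteful Step Is a Boundary Step}

\begin{lemma}\label{lem:caseboundary}
If the last wasteful step is a boundary step, then agent $i$ is served.
\end{lemma}
\begin{proof}
Take $x,y,z,\delta$ from that step, and let $g,g'$ be its goods of values $x,y$. Then $x+y>22$ and $11<x<13.5$. Put $d=27-2x$. Both $d$ and $\delta$ are less than $\min(5,z-6)$.

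We will choose $\rho=\max(6,d+\delta)$ or $\rho=\max(4.875,d+\delta)$; both are legal. Let $\eta=\rho/2$. Let $f=F/2$, with capacity $3$, where $F$ is the ladder with $L=6$ and
\[
(\theta_1,\dots,\theta_5)=(\eta,\ x,\ 33-x-\eta,\ 33-2\eta,\ 33-\eta).
\]
Condition \eqref{eq:ladder} reads $\rho\le x$ and $\rho\le d+6$, and both hold.

Every hard step with $q=1$, up to and including the boundary step, is safe. Either $g$ has rank below $k$, or $\{g,g',2k+1\}$ is an accepted candidate. So $e_1\le x$ and $f(S)\le3$. If the new partner of a good $j<k$ has value at most $x$, the bag weighs at most $2+1$. Otherwise $v(2k-1-j)>x$, so $v(2k-j)\ge x$ and $v(2k+1-j)\ge y$. Then $v(j)<27-y$, and the partner has value at most $v(k)<27-x$. The bag has value below $32$, so it weighs at most $3$ by symmetry.

After the boundary step all leaders have value at least $x$, so $f$ has margin $\rho-d\ge\delta$ with unit $\rho$. Later hard steps are not wasteful, so their last good is small, and they are safe.

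If no hard step has $q\ge2$, then Observation~\ref{obs:start} and Lemma~\ref{lem:margin}(b) finish the proof. Otherwise, consider the last hard step with $q\ge2$. It suffices to show that removing $C_q$ there leaves $\rho\,\Phi_f\ge-(\rho-d)$. Let $c=v(2k+1)<9$ at that step. All later pool values in the hard run, including $z$, are at most $v(k+1)<(27-c)/2$. Hence
\[
d,\ \delta<7.5-c/2.
\]

\emph{Case 1: no step of type four precedes that step.} Then Lemma~\ref{lem:linear} applies at its start. Take $\rho=\max(6,d+\delta)<9$. By Lemma~\ref{lem:linear}(c), $w\le9f$ on the pool.

Let $\psi(t)=t-9f(t)$, which increases only where $f$ is constant. So $\psi\le4.5$ on $[0,x+\eta]$, $\psi\le5.5$ on $[0,21]$, and $\psi(t)\le(t-9)^+$ for $t\le10.5$. Consider a bag $B$ with values $a\ge b$, where $b<10.5$. If $b\le9$ or $a\le x+\eta$, then $\psi(a)+\psi(b)\le6$. Otherwise $f(B)\ge2.5$. In both cases $9(3-f(B))^+\le33-v(B)$. By \eqref{eq:convert}, the surplus is at least $-(c-5.4)/9$. This suffices, because
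\[
1-d/\rho\ \ge\ 1-d/6\ >\ (c-3)/12\ \ge\ (c-5.4)/9.
\]

\emph{Case 2: a step of type four precedes that step.} Then all large values exceed $8.25$, $q=2$, $v(k)<10.5$, and $v(k+1)<9.375$. Also $d,\delta<3.375$, so $x>11.8$. Take $\rho=\max(4.875,d+\delta)$. Then $\rho<6.75$ and $\rho+x<19.125$.

By Lemma~\ref{lem:H}, $\Phi_h\ge-1/4$ at the start of the step, where $h=h_{9.375,\,4.875}$. On the pool, $\rho f\ge4.875\,h$. For a bag $B$ with larger value $a$, which is below $18.75$, we have
\begin{align*}
4.875\,(4-h(B))&=\min\{9.75,\ \max(4.875,\,19.125-a)\},\\
\rho\,(3-f(B))^+&\le\max\{\rho/2,\ \rho-(a-x)^+\}.
\end{align*}
The first quantity is at least the second for every bag. For the bag of $g$, which is not $B_k$, it is larger by at least $19.125-x-\rho$. For $B_k$ the first quantity is at least $8.625$, while the two pool goods of $C_2$ account for $9.75$. Therefore, after removing $C_2$,
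\[
\rho\,\Phi_f\ \ge\ (19.125-x-\rho)-1.125-4.875/4\ >\ 27-2x-\rho\ =\ -(\rho-d).\qedhere
\]
\end{proof}

\paragraph{Recap:} We assumed that agent $i$ is never served. Lemma~\ref{lem:casegap} excludes gap steps. By Lemma~\ref{lem:types}, either there is no wasteful step, or the last one is of type five, type four, outer, or boundary. Lemmas~\ref{lem:case0}, \ref{lem:casefour}, \ref{lem:caseouter}, and~\ref{lem:caseboundary} give a contradiction in each case. This proves Theorem~\ref{thm:main}.

\appendix

\section{Missing Proof of Section~\ref{sec:main}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:phase1}]
Let $V$ be the set of values of the original goods, together with $0$. A \emph{chunk} is a multiset of sum at least $\rho_0$. Given a multiset over $V$ and some disjoint chunks in it, count each chunk as \emph{worth} $\mu_0$ and every other element as worth its value. Call the multiset \emph{full} if, for some choice of chunks, its total worth is at least $33$. Call $p:V\to[0,\infty)$ \emph{sound} if $p(P)\ge1$ for every full $P$.

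If there is no heavy pair, a multiset is full exactly when its sum is at least $33$. In either case, the hypotheses of the lemma imply that $f/W$ is sound. We prove by induction over Phase~1 that every sound $p$ gives the remaining goods a total price of at least $k$.

Initially, every bundle of value at least $33$ has price at least $1$. Since $\APS_i\ge33$, one such bundle has price at most $p(M)/n$. Hence $p(M)\ge n$.

Now let $\{j,r\}$ be allocated, with $a=v(j)$ and $t=v(r)$. Soundness is a finite system of linear inequalities, so it suffices to consider a coordinatewise minimal sound $p$. Then every value of positive price lies in a full multiset of price exactly $1$. It follows that $p(0)=0$, $p\le1$, and $p$ is nondecreasing.

If $p(a)+p(t)\le1$, the induction step is immediate. So assume
\[
\eps:=p(a)+p(t)-1>0.
\]
Then both prices are positive, and $t>0$. Take full multisets $P\ni a$ and $Q\ni t$ of price $1$. The multiset $(P-a)+(Q-t)$ has price $1-\eps$, so it is not full. This excludes two cases.

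\begin{itemize}
\item Suppose $a+t\le33$. If neither $a$ nor $t$ lies in a chunk, the remaining worth is at least $66-33$. If both do, discarding the two chunks loses at most $22$. Suppose that only one does, say $t$ lies in a chunk $C$; the other case is symmetric. Then $P-a$ is worth at least $t$. Either it contains a chunk, which can replace $C$, or its sum is at least $t$, and it can replace $t$ within $C$. In each case $(P-a)+(Q-t)$ is full.
\item Suppose the pair is heavy and $t\le11$. Since $a>\mu_0$, we may assume that $a$ lies in no chunk. Then $P-a$ is worth at least $33-a>6+v(r+1)\ge\rho_0$, so its sum is at least $\rho_0$. As a single chunk it is worth $\mu_0\ge t$. It can therefore replace $t$, or the chunk containing $t$, and again $(P-a)+(Q-t)$ is full.
\end{itemize}

Thus $a+t>33$ and $t>11$. Again we may assume that $a$ lies in no chunk. The multiset $P-a$ can be given worth at least $11$: directly if $a\le22$, and as a chunk otherwise, because then the pair is heavy and $\mu_0=11$. So $(P-a)+\{t,t\}$ is full, which gives
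\begin{equation}\label{eq:double}
p(a)\le2p(t).
\end{equation}

Let $\alpha=\min(2\eps,2p(a)-1)$, so that $\eps\le\alpha\le1$. Obtain $p'$ from $p$ by subtracting $\alpha$ at all values that are at least $a$, and subtracting $\eps$ at all values in $[t,a)$. Every value that is at least $t$ keeps a price of at least $1-p(a)\ge0$.

We claim that every full multiset has $p'$-price at least $1-\alpha$. This is clear if the total subtracted from it is at most $\alpha$. Otherwise one of the following holds.
\begin{itemize}
\item It has an element that is at least $a$ and another that is at least $t$. These two have price at least $(p(a)-\alpha)+(1-p(a))=1-\alpha$.
\item We have $\alpha=2p(a)-1$, and it has two elements in $[t,a)$. They have price at least $2(1-p(a))=1-\alpha$.
\item We have $\alpha=2\eps$, and it has three elements in $[t,a)$. They have price at least $3(1-p(a))$, which is at least $1-2\eps$ by \eqref{eq:double}.
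\end{itemize}

By the induction hypothesis for $p'/(1-\alpha)$, or trivially if $\alpha=1$, the current goods have $p'$-price at least $k(1-\alpha)$. Since $r-j\ge2(k-j)+1$, the total subtracted from them is at least $j\alpha+(r-j)\eps\ge k\alpha+\eps$. So their $p$-price is at least $k+\eps$. Removing the pair, whose price is $1+\eps$, leaves at least $k-1$.
\end{proof}

\end{document}
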